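\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Ratner's drift and minimal self-joinings\\ for analytic diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 3$ we construct a real-analytic, volume-preserving diffeomorphism $F$ of $\T^d$ which is uniquely ergodic, mixing and has minimal self-joinings of all orders (the smooth examples of this property in the literature are flows). The joinings are classified by a drift argument of Ratner's type, similar in part to the one used in~\cite{KK} for surface flows. As a consequence, $F$ is prime, commutes only with its own powers and is not the time-one map of any measurable flow.
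\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
The smooth realization problem asks which probability-preserving automorphisms occur as volume-preserving diffeomorphisms of compact manifolds, see~\cite{FaKat,Banff}. According to the recent preprint~\cite{OAI}, zero entropy is not a sufficient condition, so the question has to be examined one property at a time. It is hardest in the real-analytic category, where a map cannot be modified locally.

The property we study is that of \emph{minimal self-joinings} (MSJ), introduced by Rudolph~\cite{Ru} as a source of counterexamples, see Section~\ref{se:joi}. It holds for Chacon's map~\cite{JRS}, for mixing rank one maps~\cite{Ki} and for some exchanges of three intervals~\cite{dJ}. None of these is given as a diffeomorphism, and we know of no published example of a volume-preserving diffeomorphism with MSJ, even of class $C^\infty$. The two usual supplies of smooth zero entropy maps fail for structural reasons. The time-one map of a flow commutes with the whole flow. The Anosov--Katok method~\cite{AK}, in its standard form, produces rigid maps, and these have an uncountable centralizer. We show that examples nevertheless exist, and that they can be real-analytic.

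\subsection{Ratner's property and minimal self-joinings}\label{se:1.2}
For flows much more is known. Ratner~\cite{Ra} classified the joinings of horocycle flows, and found MSJ among them, by showing that nearby orbits slowly drift apart along the flow direction. Fr\k{a}czek and Lema\'nczyk carried this mechanism over to special flows over rotations~\cite{FL1} and obtained singular flows with MSJ in dimension two~\cite{FL2}. Fayad and Kanigowski~\cite{FaKan} introduced its switchable version, in which the drift may be observed either in the future or in the past. Kanigowski and Ku\l{}aga-Przymus~\cite{KK} proved the switchable property for surface flows over interval exchanges of bounded type, and deduced mild mixing. Recently, Zhai~\cite{Zh} proved MSJ for typical Arnol'd flows on the torus. In a different direction, Fayad~\cite{Fa2} built differentiable mixing flows of rank one, and such flows have MSJ by~\cite{Ry}.

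In all these results the off-diagonal joinings are indexed by $\R$, so no individual map of the flow has MSJ. For a single map the property has the following consequences.
\begin{prop}[\cite{Ru,JR}]\label{pr:cons}
A weakly mixing automorphism with MSJ is prime, i.e.\ it has no proper non-trivial factor, and every automorphism commuting with it is one of its powers.
\end{prop}

\subsection{Main result and its consequences}
Let $\mu$ be Lebesgue measure on $\T^d=\R^d/\Z^d$.
\begin{thm}\label{main}
For every $d\geq 3$ there exists a real-analytic diffeomorphism $F$ of $\T^d$, preserving $\mu$, which is uniquely ergodic, mixing and has minimal self-joinings of all orders. Both $F$ and $F^{-1}$ extend holomorphically to $\mathbb{C}^d/\Z^d$.
\end{thm}
A root of $F$ would commute with $F$, and the time-one map of a flow has roots. Hence Proposition~\ref{pr:cons} gives the following.
\begin{cor}
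The diffeomorphism $F$ is prime and its measure-theoretic centralizer is $\{F^j:j\in\Z\}$. It has no measure-preserving root of any order $k\geq 2$, and it does not embed in a measurable flow.
\end{cor}

\begin{rem}
One step of the proof, Lemma~\ref{lm:drift}, is organized as in~\cite{KK}. One first \emph{detects} a drift between two orbits and then \emph{keeps} it for a definite proportion of the time. This is done on a window of time which is selected after the pair of points, in the future or in the past, so that both orbits stay where the shear is under control. In~\cite{KK} this means away from the singularities; here it means inside an arc on which the shear is steep. We do not claim that $F$ has any of the named Ratner properties.
\end{rem}

\begin{rem}
The construction descends from Fayad's analytic mixing flows~\cite{Fa1}, where shears depending on different coordinates act on overlapping ranges of time (an idea going back to Yoccoz~\cite{Yo}), and from its combination with the Anosov--Katok method in~\cite{FaKat}. The new point is that the \emph{direction} of the shear changes at every step, following an algorithm of Jacobi--Perron type. This is what removes the commuting flow.
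\end{rem}

\begin{rem}
A circle diffeomorphism preserving Lebesgue measure is an isometry, so the theorem fails for $d=1$. We do not know whether it holds for $d=2$.
\end{rem}

\section{Basic definitions}
We write $\|t\|$ for the distance from $t$ to $\Z$, $e(t)=e^{2\pi it}$, and $\dist$ for the flat metric on $\T^d$. A \emph{character} is a linear form on $\R^d$ with integer coefficients. We also regard it as a map $\T^d\to\T$.

\subsection{Joinings}\label{se:joi}
Let $T$ be an ergodic automorphism of $(X,\mu)$. An \emph{$r$-fold self-joining} of $T$ is a $T\times\dots\times T$-invariant probability measure on $X^r$ all of whose marginals are $\mu$. It is \emph{off-diagonal} if it is the image of $\mu$ under a map $z\mapsto(T^{j_1}z,\dots,T^{j_r}z)$. We denote by $\Delta_j$ the image of $\mu$ under $z\mapsto(z,T^jz)$.
\begin{df}[\cite{JR}]
The automorphism $T$ has \emph{minimal self-joinings of all orders} if for every ergodic $r$-fold self-joining, $r\geq2$, the coordinates can be divided into blocks so that the joining is a product of off-diagonal measures on the blocks.
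\end{df}

\subsection{Measures and exponential sums}
We equip $(\T^d)^r$ with the sum of the metrics, and its probability measures with the distance
$$
W(\nu,\nu')=\sup\Big\{\int\varphi\,d\nu-\int\varphi\,d\nu' : \Lip(\varphi)\leq 1\Big\}.
$$
This distance is jointly convex and induces the weak topology. For a rational subspace $E\subset\R^d$ we let $\lambda_{x,E}$ be the Haar probability measure on the image of $x+E$ in $\T^d$.
\begin{rem}\label{re:fourier}
Let $\Phi$ be a fixed homeomorphism of $(\T^d)^r$. If each Fourier coefficient of $\nu_k-\nu_k'$ tends to zero, then $W(\Phi_*\nu_k,\Phi_*\nu'_k)\to0$. This follows from weak compactness.
\end{rem}
We will use van der Corput's estimate~\cite[Theorem 5.9]{Ti}. If $\phi$ is a real $C^2$ function on an interval $I$ with $|I|\geq1$, and $0<\beta\leq|\phi''|\leq C\beta$ on $I$, then
\begin{equation}\label{vdc}
\sum_{t\in I\cap\Z}e(\phi(t))=O_C\big(|I|\beta^{1/2}+\beta^{-1/2}\big).
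\end{equation}

\subsection{Analytic diffeomorphisms}
Let $\cD$ be the group of volume-preserving diffeomorphisms $f$ of $\R^d$ which commute with integer translations and for which $f$ and $f^{-1}$ extend to entire maps. We use the same letter for the induced map of $\T^d$. Put
$$
|f-g|_R=\sup_{|\operatorname{Im}x|\leq R}\big(|f(x)-g(x)|+|f^{-1}(x)-g^{-1}(x)|\big).
$$
Composition is continuous for the topology given by these distances. If $\sum_n|f_{n+1}-f_n|_n<\infty$, then $(f_n)$ converges in $\cD$.

\section{Translations and their characters}\label{se:ar}
Fix $d\geq3$. Let $m_1<m_2<\dots$ be positive integers, to be chosen in Section~\ref{se:choice}. Put $H_k=0$ for $k\leq0$ and $H_1=1$. Put $\xi_0=0$ and let $\xi_1,\dots,\xi_d$ be the coordinate characters. For $n\geq1$ define
\begin{equation}\label{rec}
H_{n+1}=m_nH_n+H_{n-d},\qquad \xi_{n+d}=\xi_{n-1}-m_n\xi_n.
\end{equation}

\begin{lem}\label{lm:gen}
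For every $n\geq1$ the characters $\xi_{n-1},\dots,\xi_{n+d-1}$ generate the group of all characters, and
\begin{equation}\label{rel}
H_n\xi_{n-1}+\sum_{i=0}^{d-1}H_{n-d+i}\,\xi_{n+i}=0.
\end{equation}
\end{lem}
\begin{proof}
Both claims hold for $n=1$. By~\eqref{rec}, replacing $\xi_{n-1}$ with $\xi_{n+d}$ does not change the group generated. The left hand sides of~\eqref{rel} for $n+1$ and for $n$ differ by $H_n(\xi_{n+d}-\xi_{n-1})+(H_{n+1}-H_{n-d})\xi_n=0$.
\end{proof}

In particular, $\xi_n,\dots,\xi_{n+d-1}$ are linearly independent. Put $Y_0=0$, and for $n\geq1$ define $Y_n\in\mathbb{Q}^d$ by
\begin{equation}\label{Y}
\xi_n(Y_n)=1,\qquad \xi_{n+1}(Y_n)=\dots=\xi_{n+d-1}(Y_n)=0.
\end{equation}
It follows from~\eqref{rel} that
\begin{equation}\label{Y2}
\xi_{n-1}(Y_n)=-H_{n-d}/H_n.
\end{equation}
Finally, let $\alpha_1=0$ and $\alpha_{n+1}=\alpha_n+Y_n/H_{n+1}$.

\begin{lem}\label{lm:alpha}
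Modulo $1$, we have $\xi_{n-1}(\alpha_n)=1/H_n$ and $\xi_{n+i}(\alpha_n)=0$ for $0\leq i\leq d-1$.
\end{lem}
\begin{proof}
The case $n=1$ is clear. In the inductive step all the equalities but one follow from~\eqref{Y}. The remaining one is
$$
\xi_{n+d}(\alpha_{n+1})=\frac1{H_n}-\frac{H_{n-d}}{H_nH_{n+1}}-\frac{m_n}{H_{n+1}}=0. \qedhere
$$
\end{proof}

For $n\geq1$ and $0\leq i\leq d-1$ put
$$
E_{n,i}=\bigcap_{k=n+i+1}^{n+d-1}\ker\xi_k .
$$
This space has dimension $i+1$. By~\eqref{Y}, it contains $Y_n,\dots,Y_{n+i}$, and these vectors are independent. Hence they form a basis, and
\begin{equation}\label{E}
E_{n,0}=\R Y_n,\qquad E_{n,d-1}=\R^d,\qquad E_{n,i}+\R Y_{n-1}=E_{n-1,i+1},
\end{equation}
the last equality holding for $n\geq2$ and $i\leq d-2$.

\begin{rem}
The objects $H_n$, $Y_n$, $\alpha_n$, $E_{n,i}$ and $\xi_0,\dots,\xi_{n+d-1}$ depend only on $m_1,\dots,m_{n-1}$. The assumption $d\geq3$ enters through the equalities $\xi_n(Y_{n-1})=\xi_{n+1}(Y_{n-1})=0$.
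\end{rem}

\section{Construction of the diffeomorphism}\label{se:con}
\subsection{Shears}
At step $n$ we use numbers $\vep_n\in(0,1)$, $b_n>0$ and a real trigonometric polynomial $\Theta_n$ on $\T$, with derivative $\theta_n=\Theta_n'$, such that:
\begin{enumerate}[(T1)]
\item the Fourier coefficients of $\Theta_n$ of orders $1,\dots,n+1$ are non-zero,
\item $|\theta_n|\leq1$ and $|\theta_n'|\leq2$ on $\T$,
\item $\theta_n'\geq\frac12$ on $[-\frac1{10},\frac1{10}]$ (the \emph{steep arc}),
\item $|\theta_n|\leq b_n$ on $[\frac14,\frac34]$ (the \emph{flat arc}).
\end{enumerate}
Such a polynomial exists for every $b_n>0$. Take a smooth odd function $\theta$ on $\T$ with $|\theta'|\leq1$, with $\theta(y)=y$ on the steep arc and $\theta=0$ on the flat arc. Approximate it in $C^1$ by a trigonometric polynomial of mean zero, and perturb the coefficients to obtain~(T1).

Put $A_n=\vep_nm_n$ and
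$$
h_n(x)=x+A_n\Theta_n(\xi_nx)\,Y_{n-1},\qquad
g_n(x)=x+\alpha_n+\frac{\vep_n}{H_n}\,\theta_n(\xi_nx)\,Y_{n-1}.
$$
Since $\xi_n(Y_{n-1})=0$ and $\xi_n(\alpha_n)\in\Z$, both maps belong to $\cD$. Let $\Phi_1=\mathrm{Id}$, $\Phi_{n+1}=\Phi_n\circ h_n$ and
$$
G_n=\Phi_n\circ g_n\circ\Phi_n^{-1},\qquad F_n(z)=\Phi_n(\Phi_n^{-1}z+\alpha_n).
$$
The \emph{$n$-th angle} of a point $z\in\T^d$ is $y_n(z)=\xi_n(\Phi_n^{-1}z)\in\T$. It is uniformly distributed under $\mu$. As $h_n$ preserves $\xi_n$ and $\xi_{n+1}$, we also have
\begin{equation}\label{angles}
y_{n-1}(z)=\xi_{n-1}(\Phi_n^{-1}z),\qquad y_{n+1}(z)=\xi_{n+1}(\Phi_n^{-1}z).
\end{equation}
By the \emph{data of level $n$} we mean $m_k$ for $k<n$, together with $\vep_k$ and $\Theta_k$ for $k\leq n$. They determine $\Phi_n$, $G_n$ and $y_1,\dots,y_n$.

For $t\in\Z$ we have $g_{n+1}^t(x)=x+t\alpha_n+ctY_n/H_{n+1}$, where
\begin{equation}\label{speed}
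c=1+\vep_{n+1}\theta_{n+1}(\xi_{n+1}x).
\end{equation}
Conjugating by $h_n$ gives $G_{n+1}^t(\Phi_nx)=\Phi_n(\Gamma_n^t(x,c))$, with the same $c$ and
\begin{multline}\label{orbit}
\Gamma_n^t(x,c)=x+t\alpha_n+\frac{ct}{H_{n+1}}Y_n\\
+A_n\Big(\Theta_n\Big(\xi_nx+\frac{ct}{H_{n+1}}\Big)-\Theta_n(\xi_nx)\Big)Y_{n-1}.
\end{multline}
The same formula with $c=1$ describes $F_{n+1}^t$.

\begin{lem}\label{lm:conv}
Fix the data of level $n$ and the polynomial $\Theta_{n+1}$. As $(\vep_{n+1},m_n)\to(0,\infty)$, both $G_{n+1}$ and $F_{n+1}$ converge to $G_n$ in $\cD$.
\end{lem}
\begin{proof}
Uniformly on complex strips, $c\to1$. Moreover, $H_{n+1}\to\infty$ and $A_n/H_{n+1}\to\vep_n/H_n$. Hence, for $t=\pm1$, the right hand side of~\eqref{orbit} tends to $g_n^t(x)$ uniformly on strips. The map $\Phi_n$ is fixed.
\end{proof}

\subsection{Equidistribution}
\begin{lem}\label{lm:tori}
Fix $n\geq2$, the data of level $n$ and $0\leq i\leq d-2$. As $m_n\to\infty$,
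$$
\sup_{x\in\T^d}W\big((\Phi_{n+1})_*\lambda_{x,E_{n,i}},\,(\Phi_n)_*\lambda_{x,E_{n-1,i+1}}\big)\to0 .
$$
\end{lem}
\begin{proof}
By Remark~\ref{re:fourier}, it is enough to compare the integrals of $e(k)$, for a fixed character $k$, against $(h_n)_*\lambda_{x,E_{n,i}}$ and $\lambda_{x,E_{n-1,i+1}}$. Put $q=k(Y_{n-1})$. If $q=0$, the two integrals are equal, by~\eqref{E}. If $q\neq0$, the second one vanishes. The first one is then an average of integrals over circles parallel to $Y_n$, each of modulus
$$
\Big|\frac1Q\int_0^Qe\big(vk(Y_n)\big)\,e\big(A_nq\,\Theta_n(v)\big)\,dv\Big|,
$$
where $Q$ is a fixed positive integer with $QY_n\in\Z^d$. Since $\theta_n$ has finitely many zeros, $\Theta_n$ maps Lebesgue measure to an absolutely continuous measure. As $A_n\to\infty$, the Riemann--Lebesgue lemma concludes the proof.
\end{proof}

\begin{lem}\label{lm:weyl}
Fix the data of level $n$. The following holds for every sufficiently large $L$. Let $m_n\geq L$, $1\leq r\leq n+1$, $x_1,\dots,x_r\in\T^d$ and $|c_i-1|\leq1/L$ for $1\le i\le r$. Assume that
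\begin{enumerate}[(i)]
\item $\|\xi_nx_i-\xi_nx_r\|\geq1/n$ for all $i<r$, or
\item $r=2$ and $\|\xi_nx_1-\xi_nx_2\|\geq L/H_{n+1}$.
\end{enumerate}
Write $H=H_{n+1}$, $x_i(t)=\Gamma^t_n(x_i,c_i)$ and
\begin{align*}
\nu&=\frac1H\sum_{0\leq t<H}\delta_{x_1(t)}\otimes\dots\otimes\delta_{x_{r-1}(t)}\otimes\delta_{x_r(t)},\\
\nu'&=\frac1H\sum_{0\leq t<H}\delta_{x_1(t)}\otimes\dots\otimes\delta_{x_{r-1}(t)}\otimes\lambda_{x_r(t),\R Y_{n-1}}.
\end{align*}
Then the images of $\nu$ and $\nu'$ under $\Phi_n\times\dots\times\Phi_n$ are at distance at most $1/n$.
\end{lem}
\begin{proof}
Consider a sequence of configurations satisfying the assumptions, with $L\to\infty$. Passing to a subsequence, we may assume that $r$ is fixed, that the same one of (i), (ii) holds throughout, and that $v_i:=\xi_nx_i\to v_i^*$. By Remark~\ref{re:fourier}, it suffices to show that the Fourier coefficient of $\nu-\nu'$ at any fixed $r$-tuple of characters $(k_1,\dots,k_r)$ tends to zero.

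Put $q_i=k_i(Y_{n-1})$. If $q_r=0$, this coefficient is zero. Let $q_r\neq0$. Then $\nu'$ does not contribute, and by~\eqref{orbit} we have to prove that
\begin{equation}\label{sum}
\sum_{0\leq t<H}e\big(\ell(t)+A_nf(t/H)\big)=o(H),\qquad f(s)=\sum_{i=1}^rq_i\Theta_n(v_i+c_is),
\end{equation}
where $\ell$ is an affine function. We claim that, along a further subsequence, $A_nf=Rg$, where $R\to\infty$, $R=O(H)$, and $g$ converges in $C^2[0,1]$ to an entire function $g_*$ which is not affine.

The functions $f$ converge to $f_*(s)=\sum_iq_i\Theta_n(v_i^*+s)$. If $f_*$ is not constant, we take $R=A_n$ and $g=f$. Suppose that $f_*$ is constant. By~(T1),
$$
\sum_iq_i\,e(lv_i^*)=0\quad\text{for }l=1,\dots,r.
$$
By Vandermonde's determinant, the numbers $q_i$ add up to zero over each group of equal $v_i^*$. Since $q_r\ne0$, this excludes~(i). So $r=2$, $v_1^*=v_2^*$ and $q_1=-q_2$. Choose lifts with $v_2-v_1\to0$ and put $\omega=|v_2-v_1|+|c_2-c_1|$. Along a subsequence,
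$$
g:=f/\omega\longrightarrow q_2\,(p+p's)\,\theta_n(v_1^*+s)\quad\text{with }|p|+|p'|=1.
$$
The limit is not identically zero and has infinitely many real zeros, so it is not affine. Also, $R:=A_n\omega\geq LA_n/H\to\infty$ and $R=O(H)$. The claim follows.

Remove from $[0,1]$ a small neighborhood of the finitely many zeros of $g_*''$. On each of the remaining intervals, the second derivative in $t$ of the phase in~\eqref{sum} is comparable to $R/H^2$. By~\eqref{vdc}, these intervals contribute $O(R^{1/2}+HR^{-1/2})=o(H)$. The removed set can be taken arbitrarily small, whence~\eqref{sum}.
\end{proof}

\subsection{Choice of the parameters}\label{se:choice}
Start with $\vep_1=\frac12$, $b_1=1$, any admissible $\Theta_1$, and $\kappa_0=1$, $L_0=10$. Given the data of level $n$, we make the following choices, in this order.

First, take $L_n\geq\max(H_n,L_{n-1})$ so large that Lemma~\ref{lm:weyl} holds with $L=L_n$. Next, take $0<\kappa_n\leq\kappa_{n-1}/2$ such that
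\begin{equation}\label{kappa}
\dist(z,z')\leq\kappa_n\ \Longrightarrow\ \|y_k(z)-y_k(z')\|\leq\frac1{2H_n}\quad\text{for }1\le k\leq n.
\end{equation}
Then put
\begin{equation}\label{b}
b_{n+1}=\big(\Lip(\Phi_n)\,(|Y_n|+|Y_{n-1}|)\big)^{-1}
\end{equation}
and choose $\Theta_{n+1}$ satisfying (T1)--(T4). Finally, take $\vep_{n+1}\leq1/L_n$ small, and after it $m_n$ large, so that:
\begin{enumerate}[(C1)]
\item $|G_{n+1}-G_n|_n\leq2^{-n}$, $|F_{n+1}-G_n|_n\leq2^{-n}$, and $\dist(G_{n+1}^tz,G_n^tz)\leq\kappa_n/2$ for all $z$ and $|t|\leq4L_n$;
\item if $n\geq2$, all the suprema in Lemma~\ref{lm:tori} are at most $1/n$;
\item $m_n\geq1000(n+1)L_n/\vep_{n+1}$;
\item if $w\in\T^d$ and $\|\xi_kw\|\leq d/m_n$ for $n-1\leq k\leq n+d-1$, then $\Lip(\Phi_n)\dist(w,0)\leq1/n$;
\item for every real $\tau\geq\frac14$, the set of $y\in\T$ with $\|\tau(1+\vep_{n+1}\theta_{n+1}(y))\|\leq2L_n/H_{n+1}$ has measure at most $1/n$.
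\end{enumerate}
Conditions (C1), (C2) and (C4) can be met by Lemmas~\ref{lm:conv}, \ref{lm:tori} and~\ref{lm:gen}, respectively. As for (C5), the distribution of $1+\vep_{n+1}\theta_{n+1}$ is an absolutely continuous measure on $[0,2]$ which does not depend on $m_n$. For $\tau\geq\frac14$ and $\beta<\frac12$, the set $\{v\in[0,2]:\|\tau v\|\leq\beta\}$ has length at most $20\beta$. So (C5) holds for large $m_n$.

By (C1), the sequences $(G_n)$ and $(F_n)$ have a common limit $F\in\cD$, and
\begin{equation}\label{close}
\dist(F^tz,G_n^tz)\leq\kappa_n\quad\text{for all }z\in\T^d\text{ and }|t|\leq4L_n.
\end{equation}
This range includes $|t|\leq H_n$. The number $c$ in~\eqref{speed} satisfies $|c-1|\leq1/L_n\leq1/10$.

\section{Separated points}\label{se:sep}
\begin{df}
A tuple $(z_1,\dots,z_r)$ is \emph{$n$-separated} if $\|y_n(z_i)-y_n(z_r)\|\geq1/n$ for all $i<r$, or if $r=2$ and $\|y_n(z_1)-y_n(z_2)\|\geq L_n/H_{n+1}$. In particular, a single point is always $n$-separated.
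\end{df}
Consider the empirical measures
$$
\cM_n(z_1,\dots,z_r)=\frac1{H_{n+1}}\sum_{0\leq t<H_{n+1}}\delta_{F^tz_1}\otimes\dots\otimes\delta_{F^tz_r}.
$$
The next result is our criterion for independence.
\begin{prop}\label{pr:sep}
Fix $r\geq1$. As $n\to\infty$, uniformly over $n$-separated tuples,
$$
W\big(\cM_n(z_1,\dots,z_r),\ \cM_n(z_1,\dots,z_{r-1})\otimes\mu\big)\to0 .
$$
\end{prop}
\begin{proof}
Apply (C2) at the levels $n-1,n-2,\dots,n-d+1$. In view of~\eqref{E}, this leads from the line $E_{n-1,0}=\R Y_{n-1}$ to $E_{n-d,d-1}=\R^d$. Since each $\Phi_k$ preserves $\mu$, we get
$$
\sup_xW\big((\Phi_n)_*\lambda_{x,\R Y_{n-1}},\mu\big)\leq\frac{d-1}{n-d+1}\quad\text{for }n>d.
$$
Together with Lemma~\ref{lm:weyl}, this proves the assertion for the orbits of $G_{n+1}$. By~\eqref{close}, passing to the orbits of $F$ changes each of the two measures by at most $r\kappa_{n+1}$.
\end{proof}

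\begin{cor}\label{co:sep}
The map $F$ is uniquely ergodic. Moreover, $\cM_n(z,z')\to\mu\otimes\mu$ uniformly over $n$-separated pairs.
\end{cor}
\begin{proof}
The case $r=1$ says that $\cM_n(z)\to\mu$ uniformly in $z$. Every invariant probability measure $\nu$ equals $\int\cM_n(z)\,d\nu(z)$, so $\nu=\mu$. The second claim now follows from the case $r=2$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
In Section~\ref{se:idea} we explain the mechanism and state two lemmas. In Section~\ref{se:proof} we deduce from them the classification of $2$-fold joinings, prove the lemmas, and then treat higher orders and mixing.

\subsection{The idea of the proof}\label{se:idea}
For a pair $(z,z')$ let $u_n=u_n(z,z')\in[-\frac12,\frac12)$ represent $y_n(z')-y_n(z)$. During a time of order $H_{n+1}$ the $n$-th angles go once around the circle, and $u_n$ hardly changes. By~\eqref{orbit}, $u_{n-1}$ meanwhile drifts by an amount of order $A_n|u_n|$. As in~\cite{KK}, two things have to be done:
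\begin{enumerate}[(A)]
\item to \textbf{detect} the drift, we move forward or backward in time, whichever first brings the pair to the steep arc;
\item to \textbf{keep} it, we use the monotonicity of the drift on that arc, which holds $u_{n-1}$ away from zero for a fixed proportion of the time.
\end{enumerate}
The outcome is the following.
\begin{lem}\label{lm:drift}
Let $n$ be sufficiently large and let $1/H_n\leq B\leq1/200$. Suppose that
$$
|u_n|\leq\frac{L_n}{H_{n+1}},\qquad|u_{n+1}|\leq\frac{L_{n+1}}{H_{n+2}},\qquad A_n|u_n|\geq1000B.
$$
Then $|u_{n-1}(F^tz,F^tz')|>B$ for at least $H_{n+1}/20$ integers $t\in[-H_{n+1},H_{n+1}]$.
\end{lem}

A typical pair of an ergodic joining other than $\mu\otimes\mu$ is $n$-separated for only finitely many $n$. Lemma~\ref{lm:drift} then forces $u_n$ to be far smaller still. At that point the recursion~\eqref{rec} identifies an integer $j$ which is the only candidate for a time shift between $z$ and $z'$. One residual displacement remains, and it is negligible when the pair lies in the flat arc.
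\begin{lem}\label{lm:orbit}
Suppose that $m_n|u_n|\to0$ and $m_{n-1}A_n|u_n|\to0$, and that $y_n(z)\in[\frac13,\frac23]$ for infinitely many $n$. Then $z'=F^jz$ for some $j\in\Z$.
\end{lem}
The arithmetic part of this lemma is a multidimensional relative of the description of the orbit of a circle rotation through continued fractions, cf.~\cite{KL}.

\subsection{Proof}\label{se:proof}
\subsubsection{Core of the proof}\label{se:core}
Let $\rho\neq\mu\otimes\mu$ be an ergodic $2$-fold self-joining of $F$. We will show that $\rho=\Delta_j$ for some $j$.

For $\rho$-a.e.\ pair, $\cM_n(z,z')\to\rho$. By Corollary~\ref{co:sep}, such a pair satisfies
\begin{equation}\label{step0}
|u_n|\leq L_n/H_{n+1}\quad\text{for all large }n.
\end{equation}

We claim that the following holds for any numbers $B_n\to0$ with $B_n\geq1/H_{n+1}$ for large $n$:
\begin{equation}\label{boot}
\begin{gathered}
\text{if $\rho$-a.e.\ pair has $|u_n|\leq B_n$ for all large $n$,}\\
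\text{then $\rho$-a.e.\ pair has $A_n|u_n|<1000B_{n-1}$ for all large $n$.}
\end{gathered}
\end{equation}
Indeed, choose $k_0$ such that the set
$$
U=\{(z,z'):|u_k(z,z')|>B_k\text{ for some }k\geq k_0\}
$$
has $\rho(U)<1/50$. By the ergodic theorem, for a.e.\ pair and all large $n$, fewer than $H_{n+1}/20$ integers $t\in[-H_{n+1},H_{n+1}]$ satisfy $(F^tz,F^tz')\in U$. In view of~\eqref{step0}, Lemma~\ref{lm:drift} with $B=B_{n-1}$ gives~\eqref{boot}.

Apply~\eqref{boot} with $B_n=L_n/H_{n+1}$. Using (C3) and $H_n\geq m_{n-1}$, we obtain for a.e.\ pair and all large $n$
$$
m_n|u_n|=\frac{A_n|u_n|}{\vep_n}\leq\frac{1000L_{n-1}}{\vep_nH_n}\leq\frac1n .
$$
Since $H_n\geq n$, we can now apply~\eqref{boot} with $B_n=1/(nm_n)$. It gives
$$
m_{n-1}A_n|u_n|\leq\frac{1000}{n-1}\quad\text{for all large }n.
$$

The first marginal of $\rho$ is $\mu$, so each of the events $y_n(z)\in[\frac13,\frac23]$ has probability $\frac13$. Hence infinitely many of them occur with probability at least $\frac13$. By Lemma~\ref{lm:orbit}, the graph of some power $F^j$ has positive $\rho$-measure. This graph is invariant and $\rho$ is ergodic, whence $\rho=\Delta_j$.

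\subsubsection{Proof of Lemma~\ref{lm:drift}}
Write $H=H_{n+1}$, $y=y_n(z)$ and $K=A_n|u_n|$. Let $c$ and $c'$ be the numbers~\eqref{speed} for $\Phi_n^{-1}z$ and $\Phi_n^{-1}z'$.

\paragraph{A formula for the drift.}
By~\eqref{angles}, \eqref{orbit}, \eqref{Y2} and Lemma~\ref{lm:alpha},
$$
y_{n-1}(G_{n+1}^tz)=y_{n-1}(z)+\frac t{H_n}-\frac{H_{n-d}}{H_n}\cdot\frac{ct}H+A_n\Big(\Theta_n\Big(y+\frac{ct}H\Big)-\Theta_n(y)\Big),
$$
and similarly for $z'$. For $|t|\leq H$, the derivative of the right hand side with respect to $c$ is at most $1+A_n\leq2m_n$ in modulus. By (T2), $|c-c'|\leq2|u_{n+1}|$. So replacing $c'$ with $c$ in the formula for $z'$ causes an error of at most
$$
\frac{4m_nL_{n+1}}{H_{n+2}}\leq\frac{4L_{n+1}}{m_{n+1}H_n}\leq\frac1{2H_n},
$$
where we used (C3). By~\eqref{kappa} and~\eqref{close}, replacing $G_{n+1}$ with $F$ for both points causes a total error of at most $1/H\leq1/(2H_n)$. Therefore
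\begin{equation}\label{dr}
\big\|u_{n-1}(F^tz,F^tz')-f(ct/H)\big\|\leq\frac1{H_n}\leq B\quad\text{for }|t|\leq H,
\end{equation}
where, for a suitable constant $f_0$,
$$
f(s)=f_0+A_n\big(\Theta_n(y+u_n+s)-\Theta_n(y+s)\big).
$$

\paragraph{Detecting the drift.}
Choose $s_0\in[-\frac12,\frac12]$ with $y+s_0=0$ modulo $1$. Its sign is the direction of time in which we move. Let
$$
J=\big[s_0-\tfrac1{20},\,s_0+\tfrac1{20}\big],\qquad I=\{t\in\Z:ct/H\in J\}.
$$
Since $|c-1|\leq\frac1{10}$, we have $I\subset[-H,H]$ and, for large $n$, $\#I\geq H/12$. By (C3), $|u_n|\leq\frac1{20}$. So for $s\in J$ both $y+s$ and $y+u_n+s$ lie in the steep arc. By (T2) and (T3), $f$ is monotone on $J$ and
$$
K/2\leq|f'|\leq2K\quad\text{on }J.
$$

\paragraph{Keeping the drift.}
The interval $f(J)$ has length at most $K/5$, so at most $K/5+2$ integers lie within $2B$ of it. For consecutive $t\in I$ the values $f(ct/H)$ differ by at least $cK/(2H)$. Hence each integer is within $2B$ of $f(ct/H)$ for at most $9BH/K+1$ values $t\in I$.

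Recall that $B\leq1/200$ and $K\geq1000B$. Also $K\leq L_n\leq H/1000$, by the bound on $|u_n|$ and (C3). Thus, for large $n$, the number of $t\in I$ with $\|f(ct/H)\|\leq2B$ is at most
$$
\Big(\frac K5+2\Big)\Big(\frac{9BH}K+1\Big)\leq0.009H+0.018H+\frac K5+2\leq\frac H{30}.
$$
At least $H/12-H/30=H/20$ values of $t$ remain. By~\eqref{dr}, each of them satisfies $|u_{n-1}(F^tz,F^tz')|>B$. \qed

\subsubsection{Proof of Lemma~\ref{lm:orbit}}
Throughout, $n$ is large. Put
$$
a_n=\Phi_n^{-1}z'-\Phi_n^{-1}z\in\T^d,\qquad D_n=A_n\big(\Theta_n(y_n(z'))-\Theta_n(y_n(z))\big)\in\R .
$$
By (T2), $|D_n|\leq A_n|u_n|$, so $m_nD_{n+1}\to0$. Since $\Phi_n^{-1}=h_n\circ\Phi_{n+1}^{-1}$ and $h_n$ preserves $\xi_n$,
\begin{equation}\label{a}
a_n=a_{n+1}+D_nY_{n-1}.
\end{equation}
Starting from $\xi_k(a_k)=u_k$ and using~\eqref{Y} and~\eqref{a}, we find that, modulo $1$,
\begin{equation}\label{xa}
\begin{aligned}
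\xi_k(a_l)&=u_k\quad\text{for }k-d+2\leq l\leq k+1,\\
\xi_k(a_{k+2})&=u_k-D_{k+1}.
\end{aligned}
\end{equation}

\paragraph{The time shift.}
Evaluate~\eqref{rel} at $a_{n+1}$. By~\eqref{xa}, the real number
\begin{equation}\label{j}
j_n=H_n(u_{n-1}-D_n)+\sum_{i=0}^{d-1}H_{n-d+i}\,u_{n+i}
\end{equation}
is an integer. We claim that it does not depend on $n$.

Apply $\xi_{n-1}$ to the equality $a_{n+1}=a_{n+2}+D_{n+1}Y_n$. Write $\xi_{n-1}=\xi_{n+d}+m_n\xi_n$ in the term with $a_{n+2}$, and use~\eqref{xa} and~\eqref{Y2}. This gives, modulo $1$,
$$
u_{n-1}-D_n=u_{n+d}+m_n(u_n-D_{n+1})-\frac{H_{n-d}}{H_n}D_{n+1}.
$$
Both sides tend to zero, so for large $n$ this is an equality of real numbers. Substituting it into~\eqref{j} and using~\eqref{rec}, we obtain
$$
j_n=H_{n+1}(u_n-D_{n+1})+\sum_{i=1}^dH_{n-d+i}\,u_{n+i}=j_{n+1}.
$$
Denote the common value by $j$.

\paragraph{The residual displacement.}
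Let $w_n=a_{n+1}-j\alpha_n$. By Lemma~\ref{lm:alpha}, \eqref{xa} and~\eqref{j}, modulo $1$,
$$
\xi_{n+i}(w_n)=u_{n+i}\quad(0\leq i\leq d-1),\qquad
\xi_{n-1}(w_n)=-\sum_{i=0}^{d-1}\frac{H_{n-d+i}}{H_n}\,u_{n+i}.
$$
All these numbers are at most $d/m_n$ in modulus. By (C4), $\Lip(\Phi_n)\dist(w_n,0)\leq1/n$. On the other hand, by~\eqref{a},
$$
z'=\Phi_n\big(\Phi_n^{-1}z+j\alpha_n+w_n+D_nY_{n-1}\big),\qquad F_n^jz=\Phi_n\big(\Phi_n^{-1}z+j\alpha_n\big).
$$
The derivative of $h_{n-1}$ along $Y_{n-1}$ equals $Y_{n-1}+A_{n-1}\theta_{n-1}(\xi_{n-1}x)Y_{n-2}$. By~\eqref{b}, the derivative of $\Phi_n=\Phi_{n-1}\circ h_{n-1}$ along $Y_{n-1}$ therefore has norm at most $m_{n-1}/b_n$. Hence
$$
\dist(z',F_n^jz)\leq\frac1n+\frac{m_{n-1}|D_n|}{b_n}.
$$

Now let $n\to\infty$ through the values for which $y_n(z)\in[\frac13,\frac23]$. The short arc from $y_n(z)$ to $y_n(z')$ is then contained in the flat arc, and (T4) gives $|D_n|\leq b_nA_n|u_n|$. So
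$$
\dist(z',F_n^jz)\leq\frac1n+m_{n-1}A_n|u_n|\to0 .
$$
Since $F_n\to F$, we conclude that $z'=F^jz$. \qed

\subsubsection{Joinings of higher order}
We argue by induction on $r\geq3$. Let $\rho$ be an ergodic $r$-fold self-joining. Its projections are ergodic, so by Section~\ref{se:core} each two-dimensional marginal is either some $\Delta_j$ or $\mu\otimes\mu$.

If one of them is $\Delta_j$, then one coordinate is almost surely $F^j$ of another. We discard it and apply the inductive hypothesis.

Otherwise the coordinates are pairwise independent. By the inductive hypothesis, the marginal on the first $r-1$ coordinates is then $\mu^{\otimes(r-1)}$. Each difference $y_n(z_i)-y_n(z_r)$, $i<r$, is uniformly distributed. So the $n$-separated tuples have $\rho$-measure at least $1-2r/n$. By invariance,
$$
\int\cM_n(z_1,\dots,z_r)\,d\rho=\rho,\qquad\int\cM_n(z_1,\dots,z_{r-1})\otimes\mu\,d\rho=\mu^{\otimes r}.
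$$
Letting $n\to\infty$ and using Proposition~\ref{pr:sep}, we get $\rho=\mu^{\otimes r}$.

\subsubsection{Mixing}
We have to show that $\Delta_j\to\mu\otimes\mu$ as $j\to+\infty$. Given a large $j$, let $n$ be such that $H_n/4\leq j<H_{n+1}/4$.

Suppose first that $j\geq4L_n$. By~\eqref{orbit}, for every $z$ the difference $y_n(G_{n+1}^jz)-y_n(z)$ is represented by
$$
\frac{cj}{H_{n+1}}\in\Big[\frac{2L_n}{H_{n+1}},\frac12\Big].
$$
By~\eqref{kappa} and~\eqref{close}, the pair $(z,F^jz)$ is $n$-separated.

Suppose now that $j<4L_n$. By the definition of $g_n$, \eqref{angles} and Lemma~\ref{lm:alpha},
$$
y_{n-1}(G_n^jz)-y_{n-1}(z)=\frac j{H_n}\big(1+\vep_n\theta_n(y_n(z))\big).
$$
By (C5) at level $n-1$, this is at distance more than $2L_{n-1}/H_n$ from $\Z$ for all $z$ outside a set of measure at most $1/(n-1)$. For such $z$, by~\eqref{kappa} and~\eqref{close}, the pair $(z,F^jz)$ is $(n-1)$-separated.

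Since $\Delta_j=\int\cM_k(z,F^jz)\,d\mu(z)$ for every $k$, in both cases Corollary~\ref{co:sep} shows that $W(\Delta_j,\mu\otimes\mu)\to0$. Thus $F$ is mixing, and Theorem~\ref{main} is proved. \qed

\begin{thebibliography}{99}
\footnotesize
\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc., 23 (1970), 1--35.
\bibitem{Banff} J. Buzzi et al., \emph{Open questions in descriptive set theory and dynamical systems}, arXiv:2305.00248.
\bibitem{dJ} A. del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math., 44 (1983), 160--188.
\bibitem{JRS} A. del Junco, M. Rahe and L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math., 37 (1980), 276--284.
\bibitem{JR} A. del Junco and D. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems, 7 (1987), 531--557.
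\bibitem{Fa1} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems, 22 (2002), 437--468.
\bibitem{Fa2} B. Fayad, \emph{Rank one and mixing differentiable flows}, Invent. Math., 160 (2005), 305--340.
\bibitem{FaKan} B. Fayad and A. Kanigowski, \emph{Multiple mixing for a class of conservative surface flows}, Invent. Math., 203 (2016), 555--614.
\bibitem{FaKat} B. Fayad and A. Katok, \emph{Constructions in elliptic dynamics}, Ergodic Theory Dynam. Systems, 24 (2004), 1477--1520.
\bibitem{FL1} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{On mild mixing of special flows over irrational rotations under piecewise smooth functions}, Ergodic Theory Dynam. Systems, 26 (2006), 719--738.
\bibitem{FL2} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{Smooth singular flows in dimension 2 with the minimal self-joining property}, Monatsh. Math., 156 (2009), 11--45.
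\bibitem{KK} A. Kanigowski and J. Ku\l{}aga-Przymus, \emph{Ratner's property and mild mixing for smooth flows on surfaces}, Ergodic Theory Dynam. Systems, 36 (2016), 2512--2537.
\bibitem{Ki} J.~L. King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math., 51 (1988), 182--227.
\bibitem{KL} C. Kraaikamp and P. Liardet, \emph{Good approximations and continued fractions}, Proc. Amer. Math. Soc., 112 (1991), 303--309.
\bibitem{OAI} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint (2026), \texttt{github.com/openai/math}.
\bibitem{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. (2), 118 (1983), 277--313.
\bibitem{Ru} D.~J. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math., 35 (1979), 97--122.
\bibitem{Ry} V.~V. Ryzhikov, \emph{Mixing, rank, and minimal self-joining of actions with an invariant measure}, Russian Acad. Sci. Sb. Math., 75 (1993), 405--427.
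\bibitem{Ti} E.~C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.
\bibitem{Yo} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque, 231 (1995).
\bibitem{Zh} Y. Zhai, \emph{Special flow systems with the minimal self-joining property}, arXiv:2507.10962.
\end{thebibliography}

\end{document}
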